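\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{\bf An integral test for the existence of transition fronts in multidimensional ignition media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_tu=\Delta u+a(x)f(u)$ in $\R^N$, $N\ge2$, with an ignition nonlinearity~$f$. On the line, transition fronts exist for every bounded and uniformly positive coefficient~$a$. We determine how close to a constant $a$ must be for their existence to be guaranteed in higher dimensions. For a nonincreasing function $\omega$, transition fronts exist in all media satisfying $|a(x)-1|\le\omega(|x|)$ if and only if $\int^\infty\sqrt{\omega(r)}\,dr/r$ converges. The critical decay is thus $(\ln|x|)^{-2}$. As a consequence, in a large class of random media there is almost surely no transition front, however weak the disorder.
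\end{abstract}

\section{Introduction and main results}

This paper is concerned with the existence of fronts for the combustion equation
\begin{equation}\label{eq}
\partial_tu=\Delta u+a(x)f(u),\qquad x\in\R^N,\quad N\ge2.
\end{equation}
The coefficient $a$, called the medium, is Lipschitz continuous and satisfies $0<\inf a\le\sup a<+\infty$. The function $f$ is Lipschitz continuous in $[0,1]$, of class $C^1$ near $1$, and of ignition type: for some $\theta\in(0,1)$,
\begin{equation}\label{hypf}
f=0\ \hbox{ in }[0,\theta]\cup\{1\},\qquad f>0\ \hbox{ in }(\theta,1),\qquad f'(1)<0.
\end{equation}
It is classical \cite{AW} that there is a unique pair $(c,\phi)$ such that
\begin{equation}\label{wave}
\phi''+c\phi'+f(\phi)=0\ \hbox{ in }\R,\qquad\phi(-\infty)=1,\quad\phi(0)=\theta,\quad\phi(+\infty)=0.
\end{equation}
Moreover $c>0$, $\phi'<0$, and both limits are approached exponentially fast. When $a\equiv1$, the planar fronts $\phi(x\cdot e-ct)$, $|e|=1$, solve \eqref{eq}.

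Our purpose is to find how much heterogeneity is compatible with the existence of fronts, in the following general sense. Throughout, an entire solution is a classical solution $u:\R\times\R^N\to(0,1)$, and $B(x,r)$ is the closed ball of center $x$ and radius $r$.

\begin{defi}[\cite{BH12}]\label{def}
An entire solution $u$ is a transition front if, for each $t\in\R$, the space $\R^N$ is the disjoint union of two nonempty open sets $\Omega_t^\pm$ and of their common boundary $\Gamma_t$, in such a way that:
\begin{enumerate}
\item[(a)] $\sup\{\dist(y,\Gamma_t):y\in\overline{\Omega^\pm_t},\ |y-x|=r\}\to+\infty$ as $r\to+\infty$, uniformly in $t\in\R$ and $x\in\Gamma_t$;
\item[(b)] $\Gamma_t$ is covered by a bounded number of rotated graphs of continuous functions;
\item[(c)] $u(t,x)\to1$ $($resp.\ $0)$ as $\dist(x,\Gamma_t)\to+\infty$ with $x\in\Omega^+_t$ $($resp.\ $\Omega_t^-)$, uniformly in $t$.
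\end{enumerate}
Its global mean speed, if it exists, is the limit of $\dist(\Gamma_t,\Gamma_s)/|t-s|$ as $|t-s|\to+\infty$.
\end{defi}

By (a) and (c), a transition front has \emph{doubly bounded width} in the terminology of \cite{Z17}: for each $\eps\in(0,1/2)$ there is $L_\eps>0$ such that, for all $(t,x)$,
\begin{align}
u(t,x)\ge\eps\ &\Longrightarrow\ \max_{B(x,L_\eps)}u(t,\cdot)\ge1-\eps,\label{W1}\\
u(t,x)\le1-\eps\ &\Longrightarrow\ \min_{B(x,L_\eps)}u(t,\cdot)\le\eps.\label{W2}
\end{align}
These two properties do not refer to any choice of interfaces.

The main result gives a necessary and sufficient condition on the decay rate of $a-1$.

\begin{thm}\label{th}
Let $N\ge2$, let $f$ satisfy \eqref{hypf}, and let $\omega:[0,+\infty)\to[0,+\infty)$ be nonincreasing.
\begin{enumerate}
\item[(i)] Assume that
\begin{equation}\label{dini}
\int_1^{+\infty}\frac{\sqrt{\omega(r)}}{r}\,dr<+\infty.
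\end{equation}
Then, for every medium with $|a(x)-1|\le\omega(|x|)$ in $\R^N$ and every unit vector $e$, equation \eqref{eq} has a transition front with global mean speed $c$, whose interfaces are graphs over $e^\perp$ with a common Lipschitz constant.
\item[(ii)] Assume that \eqref{dini} fails. Then there is a $C^\infty$ medium, with all derivatives bounded, such that
$$1\le a(x)\le1+\omega(|x|)\ \hbox{ in }\R^N,\qquad a(x)\to1\ \hbox{ as }|x|\to+\infty,$$
and such that no entire solution of \eqref{eq} has doubly bounded width. In particular, there is no transition front.
\end{enumerate}
\end{thm}

For $\omega(r)=\kappa(\ln(2+r))^{-p}$ with $\kappa>0$ and $p\ge0$, condition \eqref{dini} means that $p>2$. The test depends neither on $N$ nor on $f$. Part (i) needs no smallness assumption, and part (ii) excludes fronts of every shape and every direction.

The square root has a geometric origin. At large scales a front obeys the laws of geometrical optics, with local speed $c\sqrt a$. A contrast of size $\eps$ can turn a ray by an angle of order $\sqrt\eps$, and no more, each time the scale doubles. Under \eqref{dini}, the total turning over large scales is small and the front remains a graph. Otherwise the medium can first align any incoming front with a prescribed axis, and then reverse its direction. The front then closes around an unburned pocket, whose disappearance violates \eqref{W2}.

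The obstruction is inherited by any medium that contains larger and larger approximate copies of the one in (ii). To state this for random media, fix a nonnegative function $\zeta\in C_c^\infty(\R^N)$, even in each variable, with $\sum_{p\in\Z^N}\zeta(\cdot-p)\equiv1$.

\begin{cor}\label{cor}
Let $(\xi_p)_{p\in\Z^N}$ be independent and identically distributed. Assume that the support of their law is a compact subset of $(0,+\infty)$ which contains an interval of positive length. Then, almost surely, equation \eqref{eq} with $a=\sum_p\xi_p\,\zeta(\cdot-p)$ has no entire solution of doubly bounded width, and hence no transition front.
\end{cor}

The situation is very different in dimension one. There, Nolen and Ryzhik \cite{NR} and Mellet, Roquejoffre and Sire \cite{MRS} proved that transition fronts exist in every medium, and Zlato\v s \cite{Z13} extended this to cylinders and to more general ignition reactions. In $\R^N$, fronts exist in periodic media of any amplitude \cite{BH02}. Other constructions deal with compact obstacles, see \cite{BHM} for bistable reactions and \cite{LZS} for periodic ignition reactions. We know of no earlier existence result for general perturbations with logarithmic decay.

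The closest earlier work is that of Zlato\v s \cite{Z17}, who gave the first ignition reactions without transition fronts in dimensions $N\ge2$. They are large on a sequence of concentric shells and small elsewhere. He also pointed out that solutions of the Cauchy problem can develop unburned pockets in weakly heterogeneous media, and that they do so almost surely in random media with short range correlations. That observation does not exclude exceptional entire solutions. To our knowledge, it was not known whether transition fronts survive small perturbations of a homogeneous ignition medium in $\R^N$, or perturbations that vanish at infinity. Theorem~\ref{th} shows that they need not, and locates the threshold.

For Fisher--KPP reactions, fronts can fail to exist already on the line \cite{NRRZ}. Hamel and Nadin \cite{HN} ruled them out by placing larger and larger favorable zones at widely separated scales, an arrangement which our medium shares. Their mechanism is the instability of the state $0$, which is absent here.

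Several tools below have antecedents. The barriers are of Fife--McLeod type \cite{FM}. The reduction to geometrical optics is classical, see \cite{BBS}, and Wang \cite{W} carried it out for entire solutions of homogeneous equations; we need a version with error bounds. Lemma~\ref{lemT} is a variant of the bounded width estimates of \cite{Z17} and of the Lipschitz estimates of \cite{W}. Lemma~\ref{lemplanar} uses the sliding method in time, as in \cite{BH12,W}. Lastly, square roots of gauges and Dini conditions are familiar at small scales in the regularity theory of almost minimal curves \cite{DLM,M}. Apart from standard parabolic theory, the proofs rely only on \eqref{wave} and on the spreading result of \cite{AW} recalled in the proof of Lemma~\ref{lemT}.

We do not treat bistable or monostable reactions, nor random media whose law has finite support. It would be interesting to know whether the same conclusions hold for them.

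\section{Proofs of Theorem~\ref{th} and Corollary~\ref{cor}}

We first attach an arrival time $T$ to each relevant solution, and construct the rays along which $T$ decreases fastest (Lemmas~\ref{lembar}--\ref{lempath}). We then estimate how much rays can turn (Lemmas~\ref{lemturn} and~\ref{lemflat}), which suffices for part (i). Lemmas~\ref{lemplanar} and~\ref{lemfunnel} provide the additional ingredients of part (ii).

We extend $f$ by $0$ outside $[0,1]$, and fix $\theta_1\in(0,1-\theta)$ such that $f$ is nonincreasing in $[1-\theta_1,+\infty)$. Let $z_0>0$ be given by $\phi(-z_0)=1-\theta_1$. One has $\phi(z)=\theta\exp(-cz)$ for $z\ge0$, and
$$|\phi'(z)|=\int_{-\infty}^z\exp(c(s-z))f(\phi(s))\,ds\le\frac{f(\phi(z))}{c}\quad\hbox{for }z\le-z_0.$$
Hence $\phi''\ge0$ in $[0,+\infty)$ and $\phi''\le0$ in $(-\infty,-z_0]$. For $m>0$, set $\rho_m(y)=|y|$ if $|y|\ge m$, and $\rho_m(y)=(m^2+|y|^2)/(2m)$ otherwise. This function is of class $C^{1,1}$, with $|\nabla\rho_m|\le1$ and $0\le\Delta\rho_m\le N/m$.

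The first lemma provides expanding and shrinking spherical barriers.

\begin{lem}\label{lembar}
There are $D,q_0>0$, depending only on $f$, with the following property. Let $b,m>0$, $q\in[0,q_0]$, $x\in\R^N$ and $\beta=N/m+Dbq$. For a Lipschitz function $R$, set
$$\underline u(t,y)=\phi\big(b(\rho_m(y-x)-R(t))\big)-q,\qquad\overline u(t,y)=\phi\big(b(R(t)-\rho_m(y-x))\big)+q.$$
Then, almost everywhere, and with $\phi'$ evaluated at the same point as $\phi$,
\begin{align*}
\partial_t\underline u-\Delta\underline u-b^2f(\underline u)&\le b|\phi'|\,(R'-bc+\beta)&&\hbox{when }R\ge m+z_0/b,\\
\partial_t\overline u-\Delta\overline u-b^2f(\overline u)&\ge b|\phi'|\,(-R'-bc-\beta)&&\hbox{when }R\ge m.
\end{align*}
\end{lem}

\begin{proof}
Let $q_0=\min(\theta,\theta_1)/2$. The function $f$ is nonincreasing in $(-\infty,\theta]$ and in $[1-\theta_1,+\infty)$, and $|\phi'|$ is bounded from below where $\theta/2\le\phi\le1-\theta_1/2$. Thus, for some $D$,
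$$f(\phi+q)\le f(\phi)+Dq|\phi'|,\qquad f(\phi-q)\ge f(\phi)-Dq|\phi'|.$$
Next, $\partial_t\underline u-\Delta\underline u=b|\phi'|(R'+\Delta\rho_m)-b^2\phi''|\nabla\rho_m|^2$. Where $|\nabla\rho_m|<1$, the condition on $R$ gives $\phi''\le0$. The last term is therefore always at most $-b^2\phi''=b^2(f(\phi)-c|\phi'|)$, and the first inequality follows. Similarly, $\partial_t\overline u-\Delta\overline u=-b|\phi'|(R'+\Delta\rho_m)-b^2\phi''|\nabla\rho_m|^2$, with $\phi''\ge0$ where $|\nabla\rho_m|<1$. This gives the second one.
\end{proof}

From now on we assume that $c=1$. This is achieved by the change of variables $(t,x)\to(c^2t,cx)$, which does not affect \eqref{dini}. We write
$$n=a^{-1/2}$$
for the inverse of the local speed. We fix $a_0\in(0,1)$ and a nonincreasing function $\varpi$ with $\varpi(+\infty)=0$, and we let $\mathcal A$ be the class of media such that
$$a_0\le a(x)\le1/a_0\quad\hbox{and}\quad|a(x)-1|\le\varpi(|x|)\qquad\hbox{for all }x\in\R^N.$$
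In the lemmas below, all media belong to $\mathcal A$. The letter $C$ denotes positive constants that depend only on $N$, $f$, $a_0$ and $\varpi$.

Besides entire solutions, we use \emph{half-space solutions}. Given a closed half-space $H$, such a solution equals $0$ for $t<0$, equals $\mathbf 1_H$ at $t=0$, and solves the Cauchy problem for $t>0$. It satisfies \eqref{eq} outside $\{0\}\times H$. The word \emph{solution} refers to either kind, with $H=\emptyset$ for entire solutions.

The barriers determine the local speed up to a sublinear error.

\begin{lem}\label{lemspeed}
There is $h_0\ge16$ such that the following holds for all solutions $u$, all $x\in\R^N$ and all $h\ge h_0$. Let $n^-$ and $n^+$ be the minimum and the maximum of $n$ in $B(x,2h)$.
\begin{enumerate}
\item[(i)] If $u(t,\cdot)\ge1-h^{-1/2}$ in $B(x,3\sqrt h)$, then $u(t',\cdot)\ge1-2h^{-1/2}$ in $B(x,h)$ for some $t'\le t+n^+h+C\sqrt h$.
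\item[(ii)] If $u(t,\cdot)\le h^{-1/2}$ in $B(x,h)$ and $B(x,h)\cap H=\emptyset$, then $u(t',x)\le1/2$ for some $t'\ge t+n^-h-C\sqrt h$.
\end{enumerate}
\end{lem}

\begin{proof}
We use Lemma~\ref{lembar} with $m=\sqrt h$ and $q=1/\sqrt h$, taking $b=1/n^+$ for (i) and $b=1/n^-$ for (ii). Then $\beta\le C/\sqrt h$. For large $h$, one also has $\phi(bm)\le q$ and $\phi(-bm)\ge1-q$.

For (i), let $R(t)=2m$ and $R'=b-\beta$, until the time $t'$ at which $R=h+m$. Since $f\ge0$, the function $\underline u$ is a subsolution of \eqref{eq} in $[t,t']\times B(x,2h)$. It lies below $u$ at time $t$, and it is nonpositive on the lateral boundary. Hence $u(t',\cdot)\ge\phi(-bm)-q\ge1-2q$ in $B(x,h)$.

For (ii), let $R(t)=h-m$ and $R'=-b-\beta$, until the time $t'$ at which $R=2m$. Then $\overline u$ is a supersolution in $[t,t']\times B(x,h)$. It is at least $q$ everywhere, and at least $1$ on the lateral boundary. Hence $u(t',x)\le2q\le1/2$. In both cases the bound on $t'$ follows from $\beta\le C/\sqrt h$.
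\end{proof}

The next lemma says that, at each point, the transition from $0$ to $1$ takes a bounded time. The reason is that values which stay away from $1$ propagate strictly more slowly than a full front.

\begin{lem}\label{lemT}
There is $K\ge1$, depending only on $N,f,a_0,\varpi$, with the following property. If $u$ is a half-space solution, or an entire solution satisfying \eqref{W1}, then there is a $K$-Lipschitz function $T:\R^N\to\R$ such that
\begin{equation}\label{T}
u(t,x)\le K\exp\Big(\frac{t-T(x)}K\Big),\qquad1-u(t,x)\le K\exp\Big(\frac{T(x)-t}K\Big)\qquad\hbox{in }\R\times\R^N.
\end{equation}
For a half-space solution, one can take $T\ge0$ in $\R^N$ and $T=0$ in $H$.
\end{lem}

\begin{proof}
\emph{Step 1: spreading.} Let $v$ solve $\partial_sv=\Delta v+a_0f(v)$ with $v(0,\cdot)=\frac{1+\theta}2\mathbf 1_{B(0,R_0)}$. By \cite{AW}, if $R_0$ is fixed large enough, there is $c_0>0$ such that $\min_{B(0,2c_0s)}v(s,\cdot)\to1$ as $s\to+\infty$. Let $s$ be large and $|y|\le c_0s/2$. Since $f'(1)<0$, the function $w=1-v$ satisfies $\partial_{s'}w\le\Delta w-\lambda^2w$ for $(s',y')\in[s/2,s]\times B(y,c_0s/2)$, with a fixed $\lambda>0$. Comparing it with
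$$\exp\big(-\lambda^2(s'-s/2)\big)+2\exp\Big(-\frac{\lambda c_0s}{2\sqrt N}\Big)\sum_{i=1}^N\cosh\big(\lambda(y_i'-y_i)\big),$$
we get $w(s,y)\le C\exp(-s/C)$. Therefore $1-v(s,y)\le C\exp(C|y|-s/C)$ for all $s\ge0$ and $y\in\R^N$.

We deduce that there is $\eta\in(0,\theta_1/2)$ such that
\begin{equation}\label{spread}
u(t,x)\ge1-\eta\ \Longrightarrow\ 1-u(t+s,x+y)\le C\exp(C|y|-s/C)\ \hbox{ for all }s\ge0,\ y\in\R^N.
\end{equation}
Indeed, if $u$ is entire or if $t\ge2$, the Harnack inequality for $1-u$ gives $u(t-1,\cdot)\ge(1+\theta)/2$ in $B(x,R_0)$, provided $\eta$ is small. In the remaining case, $0\le t<2$ and the heat kernel bound gives $\dist(x,H)\le C$. Then $u(0,\cdot)=1$ in a ball of radius $R_0$ at bounded distance from $x$. In both cases we compare $u$ with a translate of $v$. Note that this step does not use the function $\varpi$.

\emph{Step 2: the time at which $u$ gets close to $1$.} Set $T_0(x)=\inf\{t:u(t,x)\ge1-\eta\}$. The set $\{u\ge1-\eta\}$ is nonempty, by \eqref{W1} if $u$ is entire. Hence $T_0<+\infty$ by \eqref{spread}. Also $T_0>-\infty$, since otherwise \eqref{spread} would give $u\equiv1$. The infimum is attained, and \eqref{spread} yields $|T_0(x)-T_0(y)|\le C(1+|x-y|)$, as well as the second bound in \eqref{T} with $T_0$ in place of $T$.

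Moreover, for each $c_1\in(0,1)$ there is $C_1$, independent of $u$ and $a$, such that
\begin{equation}\label{lip0}
|T_0(x)-T_0(y)|\le|x-y|/c_1+C_1\qquad\hbox{for all }x,y.
\end{equation}
Indeed, for large $h$, \eqref{spread} and Lemma~\ref{lemspeed}(i) give $T_0\le T_0(x)+n^+h+C\sqrt h$ in $B(x,h)$. If $h$ is fixed large enough, this is at most $T_0(x)+h/c_1$ for all $x$ outside a fixed ball. When a segment is cut into pieces of length $h$ and a remainder, only a bounded number of pieces meet that ball. This proves \eqref{lip0}.

\emph{Step 3: the upper bound.} Let $\tilde f$ satisfy the same assumptions as $f$, with $\tilde f=f$ in $[0,1-\eta]$ and $\tilde f<f$ in $(1-\eta,1)$. Its front $(\tilde c,\tilde\phi)$ satisfies $\tilde c<1$.\footnote{Write $|\phi'|=P(\phi)$ and $|\tilde\phi'|=\tilde P(\tilde\phi)$. Then $P'=c-f/P$ in $(0,1)$ and $P(s)=cs$ in $[0,\theta]$, and similarly for $\tilde P$. If $\tilde c\ge c$, then $\tilde P\ge P$, whence $\int_0^1\tilde f=\tilde c\int_0^1\tilde P\ge c\int_0^1P=\int_0^1f$. This is false.} Fix $b>1$, $m>0$ and $c_1,c_2$ with
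$$b\tilde c+N/m<c_2<c_1<1,$$
and fix $R_1$ such that $a\le b^2$ outside $B(0,R_1)$. Given $x\in\R^N$ and a small $q>0$, consider
$$\overline u(s,y)=\tilde\phi\big(b(R(s)-\rho_m(y-x))\big)+q.$$
At a point where $\theta<\overline u<1-\eta$ and $|y|\le R_1$, one has $|\tilde\phi'|\ge1/C$ and $|R(s)-|x||\le C_2$ for some constant $C_2$. We let $R'=-\Lambda$ while $|R-|x||\le C_2$, and $R'=-c_2$ otherwise. If the constant $\Lambda\ge c_2$ is large enough, Lemma~\ref{lembar} applied to $\tilde f$ shows that $\overline u$ is a supersolution of \eqref{eq} wherever $\overline u<1-\eta$ and $R\ge m$.

Let $r(s)=c_1(T_0(x)-C_1-1-s)$. In the cone $\{|y-x|\le r(s)\}$, inequality \eqref{lip0} gives $s+1\le T_0(y)$. Thus $u<1-\eta$ in this cone, and the cone does not meet $\{0\}\times H$. Let $C_3>0$ satisfy $\tilde\phi(-bC_3)\ge1-\eta$. Take any $t$ with $r(t)\ge2C_2+C_3+m$, and prescribe $R(t)=r(t)-2C_2-C_3$. Then
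$$R(s)\ge m\quad\hbox{and}\quad r(s)-R(s)\ge C_3+(c_1-c_2)(t-s)\qquad\hbox{for all }s\le t.$$
In particular, $\overline u\ge1-\eta>u$ on the lateral boundary of the cone.

We also have $u(s,\cdot)\le\overline u(s,\cdot)$ in $B(x,r(s))$ for all very negative $s$. This is clear for a half-space solution. For an entire solution and $q\le\eta$, property \eqref{W1} shows that $u(s,y)\ge q$ is possible only if $|y-x|\ge r(s)-L_q$. At such points $\overline u\ge1-\eta$ when $s$ is very negative.

The comparison principle in the cone now gives $u(t,x)\le\tilde\phi(b(R(t)-m/2))+q$. Letting $q\to0$, we get $u(t,x)\le C\exp((t-T_0(x))/C)$. For the other values of $t$, this bound is trivial.

Finally, the function $T(x)=\inf_y\big(T_0(y)+|x-y|/c_1\big)$ is $(1/c_1)$-Lipschitz, and $T_0-C_1\le T\le T_0$ by \eqref{lip0}. It has all the required properties.
\end{proof}

With this value of $K$, any $K$-Lipschitz function satisfying \eqref{T} is called an \emph{arrival time} of $u$. Setting $K'=K\ln(2K)$, we have
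\begin{equation}\label{half}
u(t,x)\ge1/2\ \Longrightarrow\ t\ge T(x)-K',\qquad u(t,x)\le1/2\ \Longrightarrow\ t\le T(x)+K'.
\end{equation}
In particular, two arrival times of the same entire solution differ by at most $2K'$.

A \emph{path from $x$} is a $1$-Lipschitz curve $\gamma$ with $\gamma(0)=x$. We denote by $n_\gamma^-(s)$ and $n_\gamma^+(s)$ the minimum and the maximum of $n$ in the ball
$$B_\gamma(s)=B\big(\gamma(s),6(1+\sqrt s)\big).$$
Given an arrival time $T$, a \emph{ray from $x$} is a path built as follows. Suppose that $\gamma(i^2)$ is known, for an integer $i\ge0$. If $B(\gamma(i^2),2i+1)$ meets $H$, the ray stops. Otherwise, $\gamma((i+1)^2)$ is a minimum point of $T$ in this ball, and $\gamma$ is affine in $[i^2,(i+1)^2]$. The rays of an entire solution never stop.

The following lemma is a form of Fermat's principle with an error bound.

\begin{lem}\label{lempath}
Let $T$ be an arrival time of a solution. Every path satisfies
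\begin{equation}\label{up}
T(\gamma(0))-T(\gamma(s))\le\int_0^sn^+_\gamma+C(1+s)^{3/4},
\end{equation}
and every ray satisfies
\begin{equation}\label{low}
T(\gamma(s'))-T(\gamma(s))\ge\int_{s'}^sn^-_\gamma-C(1+s)^{3/4}\qquad\hbox{for }0\le s'\le s.
\end{equation}
\end{lem}

\begin{proof}
With the notation of Lemma~\ref{lemspeed}, we have for all $h\ge1$
$$\max_{B(x,h)}T\le T(x)+n^+h+C\sqrt h,\qquad\min_{B(x,h)}T\le T(x)-n^-h+C\sqrt h,$$
the second bound being valid when $B(x,h)\cap H=\emptyset$. For $h\le h_0$ this follows from the Lipschitz continuity of $T$. For $h\ge h_0$, \eqref{T} allows us to apply Lemma~\ref{lemspeed}(i) at a time $T(x)+C\sqrt h$, and Lemma~\ref{lemspeed}(ii) at a time $\min_{B(x,h)}T-C\sqrt h$. We then use \eqref{half}.

Now take $h=2i+1$. We apply the first bound at $\gamma((i+1)^2)$ and, for a ray, the second one at $\gamma(i^2)$. The balls of radius $2h$ around these points lie in $B_\gamma(\sigma)$ for all $\sigma\in[i^2,(i+1)^2]$. It remains to sum over $i$. The errors add up to at most $C(1+s)^{3/4}$, and the incomplete steps at the ends cost at most $C(1+\sqrt s)$.
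\end{proof}

The mean direction of a ray from $x$ is the vector
$$\nu(s)=\frac{\gamma(s)-x}{s},\qquad|\nu(s)|\le1.$$
The next lemma shows that rays are almost straight, and that their turning is controlled by the square root of the defect $1-|\nu|$.

\begin{lem}\label{lemturn}
Let $T$ be an arrival time of a solution, and let $\mu(s)=C(\varpi(\sqrt s)+s^{-1/4})$ with $C$ large enough. For $s\ge1$,
\begin{equation}\label{lip}
|T(x)-T(y)|\le|x-y|+s\mu(s)\qquad\hbox{whenever }|x-y|\le s,
\end{equation}
and every ray from $x$ satisfies
\begin{equation}\label{straight}
T(x)-T(\gamma(s))\ge s-s\mu(s),\qquad1-|\nu(s)|\le2\mu(s).
\end{equation}
In \eqref{straight}, $\varpi$ may be replaced by any nonincreasing function $\omega_0$ such that $|a-1|\le\omega_0(|\cdot|)$ in $B(x,13s)$. Furthermore,
\begin{equation}\label{turn}
|\nu(s')-\nu(s)|\le\sum_{i\ge0,\ 2^{-i}s>s'}\sqrt{2(1-|\nu(2^{-i}s)|)}\qquad\hbox{for }0<s'\le s.
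\end{equation}
\end{lem}

\begin{proof}
Let $\gamma$ be a ray or a unit speed segment. If $\sigma\le s$ and $|\gamma(\sigma)|\ge13\sqrt s$, then $|n_\gamma^\pm(\sigma)-1|\le C\varpi(\sqrt s)$. The other values of $\sigma\le s$ lie in an interval of length at most $Cs^{3/4}$. This is obvious for a segment. For a ray, apply \eqref{low} between two such values, and use that $T$ is Lipschitz and $n\ge\sqrt{a_0}$. Lemma~\ref{lempath} now gives \eqref{lip} and the first inequality in \eqref{straight}. Taking $y=\gamma(s)$ in \eqref{lip} gives the second one. Only the values of $a$ in $B(x,13s)$ enter the integrals used for \eqref{straight}.

For $s/2\le s'\le s$, write $\nu=\nu(s)$ and $\nu'=\nu(s')$. Since $\gamma$ is $1$-Lipschitz,
$$(s-s')^2\ge|s\nu-s'\nu'|^2=(s-s')\big(s|\nu|^2-s'|\nu'|^2\big)+ss'|\nu-\nu'|^2.$$
As $|\nu'|\le1$, we obtain $|\nu-\nu'|^2\le\frac{s-s'}{s'}(1-|\nu|^2)\le2(1-|\nu|)$. Iteration gives \eqref{turn}.
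\end{proof}

We say that $T$ is \emph{flat in the direction $e$} if
\begin{equation}\label{flat}
\sup_{x\in\R^N}\big|T(x+y)-T(x)-y\cdot e\big|=o(|y|)\qquad\hbox{as }|y|\to+\infty.
\end{equation}
Under condition \eqref{dini}, a direction imposed on the rays at a very large scale is transmitted to all intermediate scales. This produces flat limits.

\begin{lem}\label{lemflat}
Let $e$ be a unit vector, and let $\omega_0$ be nonincreasing and satisfy \eqref{dini}. Let $a_j\in\mathcal A$ converge locally uniformly to $a\in\mathcal A$. Let $u_j$ be solutions in the media $a_j$, with arrival times $T_j$. If they are half-space solutions, assume that $T_j(0)\to+\infty$. Suppose that, for each $x\in\R^N$, there are rays $\gamma_j$ of $T_j$ from $x$ and numbers $s_j\to+\infty$ such that
$$\nu_j(s_j)\to-e,\qquad|a_j-1|\le\omega_0(|\cdot|)\ \hbox{ in }B(x,13s_j)\ \hbox{ for large }j.$$
Then, along a subsequence, $u_j(\cdot+T_j(0),\cdot)$ and $T_j-T_j(0)$ converge locally uniformly to an entire solution $u$ of \eqref{eq} and to an arrival time $T$ of $u$ which is flat in the direction $e$.
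\end{lem}

\begin{proof}
The convergence follows from parabolic estimates and the Arzel\`a--Ascoli theorem. The bounds \eqref{T} pass to the limit, and then $0<u<1$ by the strong maximum principle. Let $\mu_0(s)=C(\omega_0(\sqrt s)+s^{-1/4})$. By Lemma~\ref{lemturn}, for each $x$ and each $s\ge2$,
$$\limsup_{j\to+\infty}|\nu_j(s)+e|\le E(s):=C\int_{s/2}^{+\infty}\frac{\sqrt{\mu_0(\sigma)}}{\sigma}\,d\sigma.$$
Condition \eqref{dini} and the substitution $r=\sqrt\sigma$ show that $E(s)\to0$ as $s\to+\infty$. By \eqref{straight},
$$T(x)-T(x-se)\ge s\big(1-\mu_0(s)-KE(s)\big)=s-o(s),$$
uniformly in $x$. Fix $\Lambda\ge1$ and take $s=\Lambda|y|$. By \eqref{lip}, as $|y|\to+\infty$,
$$T(x+y)\le T(x-se)+|y+se|+o(s)\le T(x)+y\cdot e+\frac{|y|}{2\Lambda}+o(|y|).$$
Since $\Lambda$ is arbitrary, this is the upper bound in \eqref{flat}. The lower bound follows by exchanging $x$ and $x+y$.
\end{proof}

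When the heterogeneity is compactly supported, a flat solution is exactly planar until it reaches the heterogeneity.

\begin{lem}\label{lemplanar}
Assume that $a-1$ has compact support. Let $u$ be an entire solution with an arrival time which is flat in the direction $e$. Then there is $t_0$ such that $u(t,x)$ depends only on $t$ and $x\cdot e$ for $t\le t_0$.
\end{lem}

\begin{proof}
By \eqref{T}, there is $t_0$ such that $u\le\theta$ on the support of $a-1$ for $t\le t_0$. Thus $\partial_tu=\Delta u+f(u)$ in $Q=(-\infty,t_0]\times\R^N$. Fix $y\perp e$. For $\tau>0$, set
$$u^\tau(t,x)=u(t-\tau,x+y),\qquad\Sigma_\tau=\{(t,x)\in Q:\ u^\tau>\theta,\ u<1-\theta_1\}.$$
By \eqref{T}, there is $C_y$ such that $T(x)+\tau-C_y\le t\le T(x)+C_y$ in $\Sigma_\tau$.

If $u^\tau\le u$ in $\Sigma_\tau$, then $u^\tau\le u$ in $Q$. Indeed, in that case $f(u^\tau)\le f(u)$ wherever $u^\tau>u$. Hence $(u^\tau-u)^+$ is a bounded subsolution of the heat equation in $Q$. At time $t-s$ it tends to $0$ uniformly in $B(0,s/(2K))$ as $s\to+\infty$, by \eqref{T}. Convolution with the heat kernel then shows that it vanishes at time $t$.

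As $\Sigma_\tau$ is empty for large $\tau$, the number $\tau^*=\inf\{\tau>0:u^\tau\le u\hbox{ in }Q\}$ is finite. Suppose that $\tau^*>0$. Then there are $\tau_j\uparrow\tau^*$ and points $(t_j,x_j)\in\Sigma_{\tau_j}$ at which $u^{\tau_j}>u$. Along a subsequence, $u(t_j+\cdot,x_j+\cdot)$ converges for $t\le0$ to a solution $v$ of the homogeneous equation. It satisfies $v(t-\tau^*,x+y)\le v(t,x)$, with equality at $(0,0)$, and $v(0,0)\ge\theta$. By the strong maximum principle, equality holds for all $t\le0$. Thus $v(-k\tau^*,ky)\ge\theta$ for all integers $k\ge0$. Using \eqref{T} and $t_j\le T(x_j)+C_y$, we get
$$\limsup_{j\to+\infty}\big(T(x_j+ky)-T(x_j)\big)\le C+C_y-k\tau^*.$$
For large $k$ this contradicts \eqref{flat}. Hence $\tau^*=0$ and $u(t,x+y)\le u(t,x)$ in $Q$. The same holds with $-y$, and the lemma follows.
\end{proof}

We now prepare the construction for part (ii). Assume, until the end of the proof of Lemma~\ref{lemfunnel}, that \eqref{dini} fails. Define
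$$r_k=\exp(2^k),\qquad\eps_k=\min\Big(4^{-k},\frac{\omega(r_{k+2})}4\Big),\qquad\delta_k=\frac{\sqrt{\eps_k}}4,\qquad J=\{k\ge2\hbox{ even}:\eps_k\ge16^{-k}\}.$$
Thus $r_{k+1}=r_k^2$, and $(\eps_k)$ is nonincreasing. The integral of $\sqrt{\omega(r)}/r$ over $[r_{k+2},r_{k+4}]$ is at most $12\cdot2^k\sqrt{\omega(r_{k+2})}$. Hence the sum of $2^k\delta_k$ over even $k$ diverges. The terms with $k\notin J$ are at most $2^{-k}$, so that
\begin{equation}\label{div}
\sum_{k\in J}2^k\delta_k=+\infty.
\end{equation}
For $k\in J$, let $k^+$ be the next element of $J$, and let $S_k=\{r_k/2\le|x|\le2r_{k+1}\}$. These shells are disjoint. For $x=(x_1,x')\in\R\times\R^{N-1}$, write $\hat x=(x_1,-x')$. Let $\mathcal B$ be the class of media such that
$$a(\hat x)=a(x)\ \hbox{ in }\R^N,\qquad1-\eps_k\le n\le1\ \hbox{ in }S_k\ \ (k\in J),\qquad n=1\ \hbox{ elsewhere}.$$
Such a medium satisfies $1\le a(x)\le1+4\eps_k\le1+\omega(|x|)$ in $S_k$. Moreover $\mathcal B\subset\mathcal A$ for the choice $a_0=1/2$, $\varpi(r)=64/\ln^2(2+r)$. We make this choice whenever we work in $\mathcal B$.

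The last lemma is the core of the construction. A finite number of shells suffices to force the direction of all rays starting near the origin, whatever the solution and whatever the medium farther away.

\begin{lem}\label{lemfunnel}
Let $e=\pm e_1$, where $e_1=(1,0,\dots,0)$. For every large $l\in J$, there are $l'\in J$ with $l'\ge l$ and a choice of $a$ in the shells $S_k$, $l\le k\le l'$, compatible with the definition of $\mathcal B$, with the following property. For every $a\in\mathcal B$ taking these values, and every arrival time of an entire solution, all rays from points of $B(0,\sqrt{r_l})$ satisfy
\begin{equation}\label{steer}
|\nu(r_l/32)+e|\le C\,2^{-l/2}.
\end{equation}
\end{lem}

We call this portion of the medium the \emph{funnel of index $l$ and direction $e$}.

\begin{proof}
Throughout the proof, $l$ is large and $k\in J\cap[l,l']$.

\emph{Step 1: the medium.} Let $\alpha(y)\in[0,\pi]$ be the angle between $y$ and $-e$. Define numbers $\alpha_i$, for $i\in J$ and $i\ge l$, by
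$$\alpha_l=2^{1-l/2},\qquad\alpha_{i^+}=\alpha_i+2^i\delta_i-2^{-i/2}.$$
They are positive, and they tend to $+\infty$ by \eqref{div}. Let $l'$ be the first $i$ such that $\alpha_{i^+}\ge\pi$. Set
$$F_k=\big\{y:\ r_k\le|y|\le r_{k+1},\ \ \alpha(y)\le\alpha_k+\delta_k\ln(|y|/r_k)\big\}.$$
We require that, in $S_k$,
\begin{equation}\label{medium}
n(y)=1-\eps_k\ \hbox{ if }\dist(y,F_k)\le\tfrac12|y|^{3/4},\qquad n(y)=1\ \hbox{ if }\dist(y,F_k)\ge|y|^{3/4}.
\end{equation}
Specifically, let $G_k$ be the set of lattice points $p$ with $\dist(p,F_k)\le\frac34|p|^{3/4}$, and take
\begin{equation}\label{lattice}
a=1+\big((1-\eps_k)^{-2}-1\big)\sum_{p\in G_k}\zeta(\cdot-p)\qquad\hbox{in }S_k.
\end{equation}
Here the lattice and $\zeta$ are those of Corollary~\ref{cor}, written in the rescaled variables. For large $l$, this choice satisfies \eqref{medium}, equals $1$ near $\partial S_k$, and is compatible with the definition of $\mathcal B$.

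Let $\gamma$ be a ray from a point $x\in B(0,\sqrt{r_l})$. By \eqref{straight},
\begin{equation}\label{where}
B_\gamma(s)\subset\{s/2\le|y|\le2s\}\qquad\hbox{for }s\ge r_l^{3/4}.
\end{equation}
The shells of index less than $k$ lie in $B(0,2\sqrt{r_k})$. Therefore
\begin{equation}\label{nminus}
n_\gamma^-(s)\ge1-\eps_k\ \hbox{ for }s\ge r_k^{3/4},\qquad n_\gamma^-(s)=1\ \hbox{ for }4r_{k+1}<s<r_{k^+}/4.
\end{equation}

\emph{Step 2: the ray hardly turns between two shells.} Since $n\le1$, inequality \eqref{up} along the segment from $x$ to $\gamma(s)$ and inequality \eqref{low} give
$$1-|\nu(s)|\le\frac1s\int_0^s(1-n_\gamma^-)+Cs^{-1/4}\qquad\hbox{for }s\ge1.$$
By \eqref{nminus}, it follows that $1-|\nu(s)|\le C4^{-k}$ for all $s\ge r_k/32$, and that
$$1-|\nu(s)|\le C4^{-k}\Big(\frac{r_{k+1}}s+\frac s{r_{k^+}}\Big)+Cs^{-1/4}\qquad\hbox{for }\frac{r_{k+1}}2\le s\le32r_{k^+}.$$
We insert these bounds in \eqref{turn} and sum the geometric series. This gives
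\begin{equation}\label{osc}
\mathop{\rm osc}_{[r_{k+1}/2,\ 32r_{k^+}]}\nu\le C2^{-k},\qquad\mathop{\rm osc}_{[r_l/32,\ 32r_l]}\nu\le C2^{-l}.
\end{equation}
Moreover, $\nu(s)$ is within $C2^{-k}$ of $\gamma(s)/|\gamma(s)|$ for $s\ge r_k/32$. Hence \eqref{osc} also holds for the angle $\alpha(\gamma(s))$.

\emph{Step 3: the ray cannot escape from $F_k$.} Say that the ray touches $F_k$ at $s$ if $\dist(\gamma(s),F_k)\le3s^{3/4}$. We claim that, if it touches $F_k$ at some $s\in[32r_k,r_{k+1}/2]$, then it also does so at some point of $[s/4,s/2]$.

Take $y\in F_k$ with $|y-\gamma(s)|\le3s^{3/4}$, so that $|y|\le s+4s^{3/4}$. Write $y=|y|(-\cos\alpha(y)\,e+\sin\alpha(y)\,e')$ with a unit vector $e'\perp e$. Consider the curve
$$r\mapsto r\big(-\cos\psi(r)\,e+\sin\psi(r)\,e'\big),\qquad\psi(r)=\min\big(\alpha(y),\,\alpha_k+\delta_k\ln^+(r/r_k)\big),\qquad0\le r\le|y|.$$
It joins $0$ to $y$. Since $|r\psi'|\le\delta_k$, its length is at most $(1+\eps_k/32)|y|$. It is radial for $r\le r_k$, and it lies in $F_k$ afterwards. Parametrize it by arc length. By \eqref{medium}, the integrand in \eqref{up} equals $1-\eps_k$ after length $r_k$, and it is at most $1$ before. As $r_k\le s/32$ and $T$ is Lipschitz, we obtain
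$$T(x)-T(\gamma(s))\le T(0)-T(y)+Cs^{3/4}\le(1-\eps_k)s+\frac{\eps_ks}{16}+Cs^{3/4}.$$
Suppose that the ray does not touch $F_k$ in $[s/4,s/2]$. Then $n_\gamma^-=1$ in this interval, by \eqref{medium} and \eqref{where}. Hence \eqref{low} and \eqref{nminus} give
$$T(x)-T(\gamma(s))\ge(1-\eps_k)s+\frac{\eps_ks}4-Cs^{3/4}.$$
The two bounds imply $16^{-k}\le\eps_k\le Cr_k^{-1/4}$, which is false for large $l$. The claim is proved.

By iteration, if $\gamma(r_{k+1}/2)\in F_k$, then the ray touches $F_k$ at some $\sigma_k\in[8r_k,32r_k]$. Consequently,
\begin{equation}\label{exit}
\alpha(\gamma(\sigma_k))\le\alpha_k+C\delta_k+Cr_k^{-1/4}\le\alpha_k+C2^{-k}.
\end{equation}

\emph{Step 4: descent through the shells.} By \eqref{where}, the point $y_k=\gamma(r_{k+1}/2)$ satisfies $r_{k+1}/4\le|y_k|\le r_{k+1}$. It therefore belongs to $F_k$ as soon as
$$\alpha(y_k)\le\alpha_k+\delta_k(2^k-\ln4)=\alpha_{k^+}+2^{-k/2}-\delta_k\ln4.$$
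This holds for $k=l'$, since the right-hand side is then at least $\pi$. If $k<l'$ and $y_{k^+}\in F_{k^+}$, then \eqref{exit} and \eqref{osc} give $\alpha(y_k)\le\alpha_{k^+}+C2^{-k}$, so it holds for $k$ as well. By downward induction, \eqref{exit} is valid for $k=l$. Together with the second bound in \eqref{osc}, this gives \eqref{steer}.
\end{proof}

We can now prove the two statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{th}]
\emph{Part (i).} Condition \eqref{dini} forces $\omega(+\infty)=0$. Thus $a\in\mathcal A$ for $\varpi=\omega$ and some $a_0$. Let $u_j$ be the half-space solution associated with $H_j=\{x\cdot e\le-j\}$, and let $T_j\ge0$ be given by Lemma~\ref{lemT}.

Fix $x$, and let $\gamma_j$ be a ray of $T_j$ from $x$. Since $T_j\ge0$, \eqref{straight} shows that the ray stops at some finite $s_j$. Then $\dist(\gamma_j(s_j),H_j)\le2\sqrt{s_j}+1$, so that
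$$s_j\,\nu_j(s_j)\cdot e\le-j+|x|+2\sqrt{s_j}+1.$$
In particular $s_j\to+\infty$. As $T_j=0$ in $H_j$, Lemma~\ref{lemturn} also gives
$$s_j(1-\mu(s_j))\le T_j(x)\le j+o(j).$$
Since $|\nu_j|\le1$, we conclude that $\nu_j(s_j)\to-e$. Taking $x=0$ also shows that $T_j(0)\to+\infty$. Lemma~\ref{lemflat} provides an entire solution $u$ with an arrival time $T$ which is flat in the direction $e$.

Choose $r>0$ such that $T(x+re)-T(x)\ge r/2$ for all $x$, and set $\widetilde T(x)=r^{-1}\int_0^rT(x+se)\,ds$. This function is $K$-Lipschitz, with $e\cdot\nabla\widetilde T\ge1/2$ and $|\widetilde T-T|\le Kr$. Define
$$\Omega_t^+=\{\widetilde T<t\},\qquad\Omega_t^-=\{\widetilde T>t\},\qquad\Gamma_t=\{\widetilde T=t\}.$$
Each $\Gamma_t$ is a $2K$-Lipschitz graph over $e^\perp$, and
$$|\widetilde T(x)-t|/K\le\dist(x,\Gamma_t)\le2|\widetilde T(x)-t|.$$
Conditions (a) and (b) of Definition~\ref{def} follow, and (c) follows from \eqref{T}. Finally, $\widetilde T$ satisfies \eqref{flat}. This gives $\dist(\Gamma_t,\Gamma_s)\ge(1-o(1))|t-s|$ as $|t-s|\to+\infty$, and it gives the reverse inequality along any line parallel to $e$. The global mean speed is therefore $1$, that is, $c$ in the original variables.

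\medskip
\emph{Part (ii).} We build a medium $a\in\mathcal B$ by induction, using the following claim.

\smallskip
\noindent\emph{Claim. Let $j\ge1$, and suppose that $a$ has been prescribed in the first finitely many shells. One can choose $M\ge j$ and prescribe $a$ in finitely many further shells so that the following holds. For every $a\in\mathcal B$ taking these values, and every arrival time $T$ of an entire solution,}
\begin{equation}\label{pocket}
\max_{B(z,M)}T\le T(z)+M/j\qquad\hbox{\emph{for some }}z\in\R^N.
\end{equation}

Since $\mu(+\infty)=0$, we can fix $M\ge j$ so large that $s=2jM$ satisfies
\begin{equation}\label{M}
3s\mu(s)+2K'\le M/(4j).
\end{equation}
We shall add two funnels, and set $a=1$ in the shells that are skipped.

The first funnel has direction $-e_1$ and a large index $l$. Put $\ell=r_l/32$, and apply \eqref{steer} and \eqref{straight} to a ray from the origin. If $l$ is large enough, we obtain
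\begin{equation}\label{reverse}
\ell\ge2KM\qquad\hbox{and}\qquad T(\ell e_1)\le T(0)-\ell/2
\end{equation}
for every arrival time of an entire solution, in every medium of $\mathcal B$ containing this funnel. Let $a^*\in\mathcal B$ take the values prescribed so far, and equal $1$ beyond.

The second funnel has direction $e_1$ and index $i\in J$, $i>l'$. Suppose that the claim fails for every large $i$. Then there are media $a_i\in\mathcal B$ with the prescribed values, and entire solutions $u_i$ whose arrival times $T_i$ violate \eqref{pocket}. We have $a_i=a^*$ in $B(0,r_i/2)$. By \eqref{steer}, Lemma~\ref{lemflat} applies with $s_i=r_i/32$ and a compactly supported $\omega_0$. It yields an entire solution $u$ in the medium $a^*$, with an arrival time $T$ which is flat in the direction $e_1$ and satisfies
\begin{equation}\label{nopocket}
\max_{B(z,M)}T\ge T(z)+M/j\qquad\hbox{for all }z\in\R^N.
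\end{equation}
By Lemma~\ref{lemplanar}, $u(t,\hat x)=u(t,x)$ for all very negative $t$. Since $a^*$ is symmetric, this holds for all $t$, by uniqueness for the Cauchy problem. Thus $x\mapsto T(\hat x)$ is also an arrival time of $u$, and
\begin{equation}\label{sym}
|T(\hat x)-T(x)|\le2K'\qquad\hbox{in }\R^N.
\end{equation}

By flatness, $T(\sigma e_1)\to-\infty$ as $\sigma\to-\infty$. Hence $T$ attains its maximum over the half-line $\{\sigma e_1:\sigma\le\ell\}$ at some point $z$. By \eqref{reverse} and the Lipschitz bound, $|z-\ell e_1|\ge M$.

Let $y=(y_1,y')\in B(0,M)$ and $p=z+y_1e_1$. Then $p$ lies on that half-line, so $T(p)\le T(z)$. Following a ray from $p$ and using \eqref{straight}, we find $w=(w_1,w')\in B(p,s)$ with $T(w)\le T(p)-s+s\mu(s)$. After replacing $w$ by $\hat w$ if necessary, and using \eqref{sym}, we have
$$w'\cdot y'\ge0,\qquad T(w)\le T(z)-s+s\mu(s)+2K'.$$
It follows that $|z+y-w|^2=|p-w|^2+|y'|^2-2w'\cdot y'\le s^2+M^2$. We apply \eqref{lip} with $2s$ in place of $s$, and then \eqref{M}:
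$$T(z+y)\le T(w)+s+\frac{M^2}{2s}+2s\mu(2s)\le T(z)+\frac M{2j}.$$
This holds for all $y\in B(0,M)$ and contradicts \eqref{nopocket}. The claim is proved.

We apply the claim successively for $j=1,2,\dots$, and obtain numbers $M_j\ge j$ and a medium $a\in\mathcal B$. By \eqref{lattice} and the definition of $\mathcal B$, it has the regularity and the bounds stated in the theorem.

Suppose that an entire solution $u$ in this medium satisfies \eqref{W1} and \eqref{W2}. By Lemma~\ref{lemT}, it has an arrival time $T$. Let $z\in\R^N$ and $t=T(z)+K'+1$. Since $u(T(z)-K',z)\le1/2$, the Harnack inequality gives $1-u(t,z)\ge\eps$, with $\eps\in(0,1/2)$ independent of $z$. By \eqref{W2}, there is $y\in B(z,L_\eps)$ with $u(t,y)\le1/2$. By \eqref{half}, $T(y)\ge T(z)+1$. Iterating, we find
$$\max_{B(z,M)}T\ge T(z)+\frac M{L_\eps}-1\qquad\hbox{for all }z\in\R^N\hbox{ and }M>0.$$
Comparing with \eqref{pocket}, we get $1/L_\eps\le1/j+1/M_j\le2/j$ for all $j$. This is impossible, and part (ii) is proved.
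\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We return to the original variables. After multiplying $f$ by a constant and dividing the $\xi_p$ by the same constant, we may assume that the support of their law contains $[1,1+\kappa]$ for some $\kappa>0$. Let $a^\sharp$ be the medium constructed above for $\omega\equiv\kappa$. By \eqref{lattice}, $a^\sharp=\sum_p\xi_p^\sharp\,\zeta(\cdot-p)$ with $\xi_p^\sharp\in[1,1+\kappa]$.

For each $j\ge1$, the event that $|\xi_p-\xi_p^\sharp|\le1/j$ for all $|p|\le j$ has positive probability. By independence, almost surely one of its translates occurs. Hence, almost surely, there are $p_j\in\Z^N$ such that $a(\cdot+p_j)\to a^\sharp$ locally uniformly.

Fix such a realization, and suppose that an entire solution $u$ satisfies \eqref{W1} and \eqref{W2}. The implication \eqref{spread} uses only the positive lower and upper bounds on $a$, so it is available here. Together with \eqref{W1}, it shows that $u(t,x)\to1$ as $t\to+\infty$, for each $x$. It also shows that $u(t,x)<1/2$ for all very negative $t$, since otherwise $u\equiv1$. We can thus choose $t_j$ with $u(t_j,p_j)=1/2$.

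A subsequence of $u(t_j+\cdot,p_j+\cdot)$ converges locally uniformly to a solution in the medium $a^\sharp$. The limit equals $1/2$ at $(0,0)$, so it takes its values in $(0,1)$. It satisfies \eqref{W1} and \eqref{W2} with $L_{\eps/2}$ in place of $L_\eps$. This contradicts Theorem~\ref{th}(ii).
\end{proof}

\end{document}
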